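# Deterministic homogenization for fully coupled fast–slow systems with nonuniformly expanding fast dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove convergence to a stochastic differential equation for deterministic fast–slow systems whose fast map is nonuniformly expanding and depends on the slow variable. For intermittent maps with a state-dependent exponent $\gamma(x)$, the result holds in the optimal range $\sup\gamma<1/2$. We identify the additional drift created by the feedback, obtain the sharp exponent for the weak error, and prove averaging for $\sup\gamma<1$. We also show by example that uniform exponential mixing and linear response of the frozen maps do not imply homogenization.

## 1. Introduction and results

We study the system
$$x_{k+1}=x_k+\varepsilon\, b(x_k,y_k)+\varepsilon^2a(x_k,y_k),\qquad y_{k+1}=T_{x_k}y_k. \tag{1}$$
The initial slow state $x_0\in\mathbb R^d$ is fixed, and only $y_0$ is random. We assume $a,b\in C_b^\infty$, meaning bounded with all derivatives bounded. The homogenization problem is to find the limit of $X^\varepsilon_t=x_{\lfloor t/\varepsilon^2\rfloor}$ as $\varepsilon\to0$.

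### 1.1 Previous results

**Without feedback**, that is, when $T_x$ does not depend on $x$, the theory was developed by Melbourne–Stuart [MS] and Kelly–Melbourne [KM]. Korepanov–Kosloff–Melbourne [KKM3] and Chevyrev–Friz–Korepanov–Melbourne–Zhang [CFKMZ] treated nonuniformly expanding maps with return times in $L^p$, $p>2$. This covers intermittent maps for all $\gamma<1/2$. Fleming-Vázquez [FV] obtained the same range of moments for nonuniformly hyperbolic maps. These proofs regard the slow variable as driven by a signal that does not depend on it.

Rates in path-space metrics are known for scalar systems with $b=h(x)v(y)$ [AM, LW] and for rapidly mixing signals [FK], again without feedback.

**With feedback**, averaging is known for fast dynamics that preserves a smooth measure [An] or is uniformly hyperbolic [Ki]. Diffusion limits and finer limit theorems are known for rapidly mixing fast dynamics with uniform expansion. See Dolgopyat [Do], Chernov–Dolgopyat [CD], Dolgopyat–Liverani [DoL] and De Simoi–Liverani [DL2]. Engel–Gkogkas–Kuehn [EGK] add noise to the fast variable and take an iterated limit.

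For nonuniformly expanding maps, [KKM1] describes the fully coupled problem as considerably harder, already at the level of averaging. To our knowledge, no homogenization theorem was known for (1) with slowly mixing maps $T_x$.

### 1.2 The limit equation

Let $\mu_x$ be the absolutely continuous invariant probability measure of $T_x$, and write $\bar v(x)=\int v(x,y)\,d\mu_x(y)$. When $\bar b\equiv0$, define a Green–Kubo function of two slow variables,
$$\Gamma^{kl}(x,z)=\lim_{s\uparrow1}\sum_{n\ge0}s^n\int b^k(x,y)\,b^l(z,T_z^nT_xy)\,d\mu_x(y). \tag{2}$$
Abel summation lets us dispense with mixing assumptions. Put
$$\Sigma(x)=\overline{b\otimes b}(x)+\Gamma(x,x)+\Gamma(x,x)^{\mathsf T},\qquad \tilde a^l(x)=\bar a^l(x)+\sum_k\partial_{z^k}\Gamma^{kl}(x,z)\big|_{z=x}.$$
The limit will be the Itô diffusion
$$dX=\tilde a(X)\,dt+\Sigma^{1/2}(X)\,dW,\qquad X_0=x_0, \tag{3}$$
whose generator is
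$$\mathcal Lf=\bar a\cdot\nabla f+\tfrac12\,\overline{b\otimes b}:\nabla^2f+\sum_{k,l}\partial_{z^k}\big(\Gamma^{kl}(x,z)\,\partial_lf(z)\big)\big|_{z=x}. \tag{4}$$
Differentiating $b(z,\cdot)$ in (2) gives the drift correction of [KM, CFKMZ]. Differentiating $T_z^n$ gives the feedback term.

### 1.3 Intermittent maps

An *intermittent family* consists of maps $T_x:[0,1]\to[0,1]$ with a fixed finite number of full branches, such that:

- On the first branch, $T_xy=y\,(1+y^{\gamma(x)}\theta(x,y))$ and $T_x'\ge1$. Here $\gamma,\theta\in C_b^\infty$, $\inf\theta>0$, $\gamma_-:=\inf\gamma>0$ and $\gamma_+:=\sup\gamma<1$.
- The other branches have inverses $E_i\in C_b^\infty(\mathbb R^d\times[0,1])$ with $0<\inf|\partial_yE_i|\le\sup|\partial_yE_i|<1$.

Examples are the Liverani–Saussol–Vaienti (LSV) maps [LSV], where $\theta=2^{\gamma(x)}$ and $E_1=(1+y)/2$, and the maps $y+y^{1+\gamma(x)}\bmod1$.

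**Theorem 1.** Let $(T_x)$ be an intermittent family, and let $y_0$ have a density.

1. The process $x_{\lfloor t/\varepsilon\rfloor}$ converges in probability, locally uniformly in $t$, to the solution of $\dot X=\bar b(X)$, $X_0=x_0$.
2. If $\gamma_+<1/2$ and $\bar b\equiv0$, then $\tilde a,\Sigma\in C_b^\infty$, and $X^\varepsilon$ converges in law in $D([0,\infty),\mathbb R^d)$ to the solution of (3).
3. Suppose in addition that the density of $y_0$ is smooth and positive. Then there is $n_0$ such that, for $t$ in bounded intervals,
$$|\mathbb Ef(X_t^\varepsilon)-\mathbb Ef(X_t)|\le C\|f\|_{C^{n_0}}\,\varepsilon^{\nu}.$$
Here $\nu=1$ if $\gamma_+<1/3$. Otherwise $\nu$ is any number less than $1/\gamma_+-2$.

The range $\gamma_+<1/2$ is optimal even without feedback [Go]. The exponents in part 3 are sharp (Proposition 11). The proof also shows that $\bar v\in C_b^\infty$ whenever $v\in C_b^\infty$, so every smooth observable can be centred. Differentiability of such averages is due to [BT, Ko].

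### 1.4 The general theorem

Let $\Lambda\subset\mathbb R^m$ and $T:\mathbb R^d\times\Lambda\to\Lambda$ be Borel. Let $Y\subset\Lambda$ be compact and convex, with nonempty interior $Y^\circ$ and normalized Lebesgue measure $dy$.

We use the maximum norm on $\mathbb R^d$ and on sequences $\mathbf x=(x_0,x_1,\dots)$ in $\mathbb R^d$. Derivatives carry the induced operator norms. Given $\delta_0>0$, call $\mathbf x$ *admissible* if $\sup_{i,j}|x_i-x_j|<\delta_0$.

**Definition.** A *smooth sequential tower* consists of $\delta_0>0$, $\lambda<1$ and countably many indices $\alpha$. Each index carries an integer $\tau_\alpha\ge1$, a number $\kappa_\alpha\ge1$, and maps $\psi_{\alpha,j}(\mathbf x,y)\in\Lambda$ for $0\le j\le\tau_\alpha$. These maps are smooth in $y\in Y$ and in admissible $(x_0,\dots,x_{\tau_\alpha-1})$. We require the following, with constants independent of $\alpha$ and $j$.

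- **(T1)** $\psi_{\alpha,\tau_\alpha}=y$, and $T_{x_j}\psi_{\alpha,j}=\psi_{\alpha,j+1}$ for $y\in Y^\circ$. For every admissible infinite $\mathbf x$, the sets $Y_\alpha(\mathbf x)=\psi_{\alpha,0}(\mathbf x,Y^\circ)$ are disjoint subsets of $Y$ whose union has full measure.
- **(T2)** $|\partial_y\psi_{\alpha,0}|\le\lambda$. For $l\ge1$, $|D^l_{\mathbf x,y}\psi_{\alpha,j}|\le C_l$ and $\sum_j|\partial_y^l\psi_{\alpha,j}|\le C_l$.
- **(T3)** $J_\alpha=|\det\partial_y\psi_{\alpha,0}|$ is positive, and $|\partial_{\mathbf x}^k\partial_y^l\log J_\alpha|\le C_{k,l}\,\kappa_\alpha^k$ for $k+l\ge1$.

This is a differentiable variant of the nonstationary inducing schemes of Korepanov–Leppänen [KLe]. It does not involve $a$, $b$ or $\varepsilon$. Put $p_\alpha=\sup J_\alpha$ and $w_\alpha=\tau_\alpha\kappa_\alpha$, and consider the moment condition
$$\sum_\alpha p_\alpha w_\alpha^k<\infty. \tag{M$_k$}$$
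Without feedback one can take $\kappa_\alpha=1$, and (M$_2$) says that the return time is in $L^2$.

**Theorem 2.** Suppose that $(T_x)$ has a smooth sequential tower and that $y_0$ has a density on $Y$.

1. Under (M$_1$), the averaging conclusion of Theorem 1(1) holds.
2. Assume (M$_2$) and $\bar b\equiv0$. Then the limit (2) exists for $|x-z|<\delta_0$, the coefficients of (3) are Lipschitz, and $X^\varepsilon$ converges in law to the solution of (3).
3. Suppose in addition that $y_0$ has a smooth positive density, and that for some $\beta\in(2,3]$ we have $\sum p_\alpha\tau_\alpha^\beta\kappa_\alpha^n<\infty$ for all $n$. Then $\tilde a,\Sigma\in C_b^\infty$, and the estimate of Theorem 1(3) holds with $\nu=\beta-2$.

**Example.** Let $d=1$, $a=0$ and $b=y-\frac12$. Let $T_x$ have two increasing affine full branches, separated at $c(x)$, where $c\in C_b^\infty$ is bounded away from $0$ and $1$. Then $b$ is an eigenfunction of the transfer operator with eigenvalue $e=c^2+(1-c)^2$. Hence
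$$\Gamma(x,z)=\frac{e(x)}{12(1-e(z))},\qquad \tilde a=\frac{e\,e'}{12(1-e)^2}.$$
So a drift appears although neither $b$ nor $\mu_x$ depends on $x$.

Proposition 12 shows why we make a hypothesis on sequences of maps and not only on the individual maps $T_x$. Our results concern smooth data and expanding fast maps. They do not subsume the results of [KKM3, CFKMZ] for Hölder data, or those of [Do] for invertible maps.

**Method.** We use standard pairs and the martingale problem, following Dolgopyat [Do, DL1], together with perturbed test functions [PSV]. The difficulty is that feedback changes the length of long excursions, so a true orbit cannot be compared with the frozen orbit of the same point. We instead prescribe the itinerary and the final fast point, and solve for the whole slow path. The Jacobian of this boundary value problem has an exact expansion in divergence form. Causality then makes the unwanted terms vanish. This controls the very long excursions with only a second moment, and it also identifies the drift.

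## 2. The frozen dynamics

Write $x\mathbf 1$ for the constant sequence. For $\rho$ on $Y$ and $v$ on $\mathbb R^d\times\Lambda$, define the following functions of $(\mathbf x,y)$:
$$P_\alpha\rho=J_\alpha\cdot\rho\circ\psi_{\alpha,0},\qquad v_j=v(x_j,\psi_{\alpha,j}),\qquad S_\alpha v=\sum_{j<\tau_\alpha}v_j .$$

**Causality.** Let $\varphi$ be a bounded function of $x_0,\dots,x_{j-1},y_0,\dots,y_j$, evaluated at $y_i=\psi_{\alpha,i}$. Then
$$\sum_{\alpha:\,\tau_\alpha\ge j}\int_Y\varphi\,P_\alpha\rho\,dy\quad\text{does not depend on }x_j,x_{j+1},\dots. \tag{5}$$
Indeed, by (T1) this sum is the integral of $\varphi\rho$ over $y_0\in Y\setminus\bigcup_{\tau_\alpha<j}Y_\alpha(\mathbf x)$, with $y_{i+1}=T_{x_i}y_i$.

Evaluating at $\mathbf x=x\mathbf 1$, define
$$P_x\rho=\sum_\alpha P_\alpha\rho,\qquad \hat v(x)[\rho]=\sum_\alpha\int S_\alpha v\,P_\alpha\rho\,dy .$$

A family $A(x)$ of linear operators on $C^\infty(Y)$ is *of class $\mathcal C^k$* if for each $l$ there is $l'$ such that $x\mapsto A(x)$ is $C^k_b$ in the operator norm $C^{l'}\to C^l$. We use the same term for families of functionals. The class is closed under composition.

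By (T2) and (T3), the $\alpha$-th terms of $P_x$ and $\hat v$ have $k$-th derivatives of order $p_\alpha\kappa_\alpha^k$ and $p_\alpha\tau_\alpha\kappa_\alpha^k$ respectively. So under (M$_k$), both $P_x$ and $\hat v$ are $\mathcal C^k$ for $v\in C_b^\infty$. Under the hypothesis of Theorem 2(3) they are $\mathcal C^k$ for all $k$.

**Lemma 3.** Under (M$_1$), $P_x$ has a smooth invariant probability density $h_x$. If $P_x$ is $\mathcal C^k$, then so are $h_x$ and
$$R_x\rho=\sum_{n\ge0}\Big(P_x^n\rho-h_x\int\rho\Big).$$

*Proof.* The operator $P_x$ is the transfer operator of a full-branch expanding map whose expansion and distortion constants are uniform in $x$. For such maps, $\|P_x^n\rho\|_{C^1}\le C\vartheta^n\|\rho\|_{C^1}$ when $\int\rho=0$, where $C$ and $\vartheta<1$ depend only on those constants [KKM2]. In particular $P_x^n1\le C$.

By (T2) and (T3), we have pointwise
$$|D^lP_x\rho|\le\lambda^lP_x|D^l\rho|+C_l\|\rho\|_{C^{l-1}}.$$
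Iterating this and inducting on $l$ gives uniform exponential decay in every $C^l$.

So $R^0_x=(I-P_x)^{-1}$ is uniformly bounded on mean-zero functions in each $C^l$. The identity $R_x^0-R_z^0=R_x^0(P_x-P_z)R_z^0$ gives continuity and then $\partial R^0=R^0(\partial P)R^0$. By induction, $R^0$ is $\mathcal C^k$. Finally, $h_x=1+R_x^0(P_x1-1)$ and $R_x\rho=R^0_x(\rho-h_x\int\rho)$. ∎

Let $\bar\tau(x)=\hat1(x)[h_x]\ge1$ be the mean return time. As usual, $\mu_x$ is defined by $\bar\tau\,\bar v=\hat v[h_x]$. If a functional $A$ satisfies $A[h_x]=0$, then
$$A[R_x\rho]-A[R_xP_x\rho]=A[\rho]. \tag{6}$$

Now assume (M$_2$) and $\bar b\equiv0$. Put $\chi(x)=\hat b(x)R_x$, which is of class $\mathcal C^2$. Let $\mathbf x^i(x,z)$ be the sequence equal to $x$ at times $<i$ and to $z$ at times $\ge i$. For $1\le i\le\tau_\alpha$, evaluating at $\mathbf x^i(x,z)$, set
$$\Gamma^{kl}_{\alpha,i}(x,z)=\int b^k_{i-1}\sum_{j=i}^{\tau_\alpha-1}b_j^l\;P_\alpha h_x\,dy+\chi^l(z)\big[b^k_{i-1}P_\alpha h_x\big].$$

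**Lemma 4.** For $|x-z|<\delta_0$, the limit (2) exists and
$$\bar\tau(x)\,\Gamma(x,z)=\sum_\alpha\sum_{i=1}^{\tau_\alpha}\Gamma_{\alpha,i}(x,z).$$
Moreover $\Sigma\ge0$, $\Sigma\in C_b^2$ and $\tilde a\in C_b^1$. Under the hypothesis of Theorem 2(3), both are $C_b^\infty$.

*Proof.* Let $P_{z,s}=\sum_\alpha s^{\tau_\alpha}P_\alpha$ and $\hat b_s[\rho]=\sum_\alpha\int\sum_{j<\tau_\alpha}s^jb^l_j\,P_\alpha\rho\,dy$, both evaluated at $z\mathbf 1$.

We have $\bar\tau\mu_x=\sum_{i\ge1}(T_x^{i-1})_*(1_{\{\tau\ge i\}}h_x\,dy)$, and the set $\{\tau\ge i\}$ is the same, up to a null set, for $x\mathbf 1$ and for $\mathbf x^i(x,z)$. Splitting orbits into excursions, $\bar\tau$ times the series in (2) therefore equals
$$\sum_{\alpha,i}\int b^k_{i-1}\sum_{j=i}^{\tau_\alpha-1}s^{j-i}b^l_j\,P_\alpha h_x\,dy+\hat b_s\big[(I-P_{z,s})^{-1}\nu_s\big],\qquad \nu_s=\sum_{\alpha,i}s^{\tau_\alpha-i}b^k_{i-1}P_\alpha h_x .$$
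Here the $(\alpha,i)$ terms are evaluated at $\mathbf x^i(x,z)$. The first sum converges as $s\uparrow1$ by dominated convergence.

For the second, work in $C^1(Y)$. By (M$_2$), the objects $P_{z,s}$, $\hat b_s$ and $\nu_s$ are Lipschitz in $s$. Since $P_z$ has a spectral gap, perturbation theory gives
$$(I-P_{z,s})^{-1}=(1-\lambda_s)^{-1}h_{z,s}\otimes m_s+R_z+o(1),$$
where $h_{z,s}=h_z+O(1-s)$ and $m_s=\int\cdot\,dy+O(1-s)$. Also $|\lambda_s|\le s$, because $P_{z,s}$ has norm at most $s$ on $L^1$.

Centring gives $\hat b_1[h_z]=0$ and $\int\nu_1=\bar\tau\,\bar b^k(x)=0$. So the pole contributes $O(1-s)$, and the second term tends to $\chi^l(z)[\nu_1]$. This proves the formula.

The derivatives of $\Gamma_{\alpha,i}$ of order $n\le2$ are $O(p_\alpha\tau_\alpha\kappa_\alpha^n)$. Under the stronger hypothesis this holds for all $n$. Summing over $\alpha$ and $i$ gives the stated regularity. Finally, $\Sigma(x)=\lim_{s\uparrow1}\sum_{n\in\mathbb Z}s^{|n|}C_n$, where $C_n$ is a stationary covariance sequence. These sums are nonnegative matrices by positivity of the Poisson kernel. ∎

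By [SV, Theorem 5.2.3], $\Sigma^{1/2}$ is Lipschitz. Hence (3) has a unique solution, and the martingale problem for $\mathcal L$ is well posed.

## 3. One excursion of the coupled system

Fix $y_*\in Y$ and an integer $r\ge4$, to be specified in Section 4. Constants $K_1,\dots,K_{r+1}$ are chosen below.

A *standard pair* is a triple $\ell=(\xi,g,\rho)$. Here $\xi\in\mathbb R^d$, $g\in C^\infty(Y,\mathbb R^d)$ satisfies $g(y_*)=0$, and $\rho$ is a smooth positive probability density on $Y$, with
$$|D^kg|\le K_k\quad(1\le k\le r+1),\qquad |D^k\log\rho|\le K_k\quad(1\le k\le r).$$
It represents the law of $(\xi+\varepsilon g(y),y)$ when $y$ has density $\rho$. In Sections 3 and 4, $(x_0,y_0)$ has this law.

Fix $\ell$, $\alpha$ and $\varepsilon\le1$. We often drop the index $\alpha$ from $\tau,\kappa,w,p$. For admissible $\mathbf x=(x_0,\dots,x_\tau)$, define
$$c_0=g\circ\psi_{\alpha,0},\qquad c_i=b_{i-1}+\varepsilon a_{i-1}\quad(1\le i\le\tau),\qquad H_j=\sum_{i\le j}c_i,\qquad \mathbf H=(H_j)_{j=0}^\tau .$$
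For $y\in Y^\circ$, the equation $\mathbf x=\xi\mathbf 1+\varepsilon\mathbf H(\mathbf x,y)$ says exactly that $(x_j,\psi_{\alpha,j})$ is an orbit of (1) that starts on the graph of $\xi+\varepsilon g$ and ends with $y_\tau=y$.

By the chain rule, (T2) and (T3), both $|\partial_y^k\mathbf H|$ and $|\partial_y^k\log P_\alpha\rho|$ are at most $\lambda K_k+C(K_1,\dots,K_{k-1})$. We choose the $K_k$ successively, as large as we wish, so that
$$|\partial_y^k\mathbf H|\le K_k-1\quad(1\le k\le r+1),\qquad|\partial_y^k\log P_\alpha\rho|\le K_k-1\quad(1\le k\le r). \tag{7}$$
From now on, constants may depend on the $K_k$, but not on $\ell$, $\alpha$ or $\varepsilon$.

Say that a smooth function $\Phi(\mathbf x,y)$ has *size $B$* if $|\partial_{\mathbf x}^k\partial_y^l\Phi|\le B\kappa^k$ for $k+l\le r$. Thus $P_\alpha\rho$ has size $Cp$. Write
$$\mathcal D_l\Phi=\sum_{\mu_1,\dots,\mu_l}\partial_{\mu_1}\cdots\partial_{\mu_l}\big(H^{\mu_1}\cdots H^{\mu_l}\Phi\big)\Big|_{\mathbf x=\xi\mathbf 1},$$
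where each $\mu_i$ runs over the scalar coordinates of $\mathbf x$.

**Lemma 5.** There is $\delta\in(0,1)$ such that, for $0\le t\le\delta/w$, the equation $\mathbf x=\xi\mathbf 1+t\mathbf H(\mathbf x,y)$ has a smooth admissible solution $\mathbf x^t(y)$ with the following properties. Put
$$\Delta_t=\det(I-t\,\partial_{\mathbf x}\mathbf H),\qquad[\Phi]_t(y)=(\Phi/\Delta_t)(\mathbf x^t(y),y).$$
Then $\|\log\Delta_t\|_{C^r}\le Ct\tau$. If $\Phi$ has size $B$ and $0\le k\le2$, then
$$\|\mathcal D_k\Phi\|_{C^{r-3}}\le CBw^k,\qquad\Big\|[\Phi]_t-\sum_{l\le k}\frac{t^l}{l!}\mathcal D_l\Phi\Big\|_{C^{r-3}}\le CB\,(tw)^{k+1}. \tag{8}$$

*Proof.* Each $c_i$ has bounded $C^{r+1}$ norm, so $\|\mathbf H\|_{C^{r+1}}\le C\tau$. In the variables $\mathbf u=\kappa(\mathbf x-\xi\mathbf 1)$ and $\eta=tw$, the equation reads
$$\mathbf u=\eta\,\tau^{-1}\mathbf H(\xi\mathbf 1+\mathbf u/\kappa,\,y).$$
For $\eta\le\delta$ with $\delta$ small, the right side is a $\frac12$-contraction of the ball $|\mathbf u|\le\delta_0/3$. Implicit differentiation bounds the $C^{r+1}$ norm of its fixed point $\mathbf u(\eta,y)$, independently of the dimension.

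For a matrix $A$, let $\|A\|_*=\sum_\nu\max_\mu|A_{\mu\nu}|$. This norm is submultiplicative and dominates $|\operatorname{tr}A|$. Since the dual of the maximum norm is the $\ell^1$ norm,
$$\|\partial_{\mathbf x}\mathbf H\|_*\le d\sum_i|\partial_{\mathbf x}c_i|\le C\tau .$$
The same bound holds for derivatives of $\partial_{\mathbf x}\mathbf H$ of order at most $r$ in unit directions. The series
$$\log\Delta_t=-\sum_{n\ge1}\frac{(t\tau)^n}{n}\operatorname{tr}\big(\tau^{-1}\partial_{\mathbf x}\mathbf H\big)^n$$
now gives the bound on $\log\Delta_t$. As $t\tau=\eta/\kappa$, it also shows that $\log\Delta_t$ is bounded in $C^r$ as a function of $(\eta,\mathbf u,y)$.

The function $\Phi/B$ is bounded in $C^r$ as a function of $(\mathbf u,y)$. Hence $[\Phi]_t/B$ is bounded in $C^r$ as a function of $(\eta,y)$. Thus $\|\partial_t^k[\Phi]_t\|_{C^{r-3}}\le CBw^k$ for $k\le3$.

It remains to show that $\partial_t^l[\Phi]_t|_{t=0}=\mathcal D_l\Phi$. This is the Lagrange–Good inversion formula [Gd], and we recall the proof. Fix $y$ and replace $\xi\mathbf 1$ by a nearby variable point $\mathbf s$. For a test function $\varphi$ supported near $\xi\mathbf 1$ and small $t$, a change of variables gives
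$$\int\varphi(\mathbf s)\,[\Phi]_t\,d\mathbf s=\int\varphi(\mathbf x-t\mathbf H)\,\Phi\,d\mathbf x .$$
Differentiate $l$ times at $t=0$ and integrate by parts. ∎

Call $\alpha$ *good* if $\varepsilon w_\alpha\le\delta$, and *bad* otherwise. For good $\alpha$, put
$$\phi_\alpha(y)=\psi_{\alpha,0}(\mathbf x^\varepsilon(y),y),\qquad\mathbf G(y)=\mathbf H(\mathbf x^\varepsilon(y),y),\qquad m_\alpha=\int[P_\alpha\rho]_\varepsilon\,dy\le Cp_\alpha .$$

**Lemma 6.** If $\delta$ is small enough, then the events $\{y_0\in\phi_\alpha(Y^\circ)\}$, for good $\alpha$, are disjoint and have probabilities $m_\alpha$. Conditionally on the $\alpha$-th event, the law of $(x_\tau,y_\tau)$ is the standard pair
$$\ell_\alpha=\big(\xi+\varepsilon G_\tau(y_*),\ \ G_\tau-G_\tau(y_*),\ \ [P_\alpha\rho]_\varepsilon/m_\alpha\big).$$

*Proof. Disjointness.* Suppose $\phi_\alpha(y)=\phi_{\alpha'}(y')$ with $y,y'\in Y^\circ$. The two slow paths are initial segments of one orbit of (1). Extend the longer path by a constant to an admissible infinite sequence. Then (T1) gives $\alpha=\alpha'$ and $y=y'$.

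*The Jacobian.* Let $\mathbf s=\mathbf x-\varepsilon\mathbf H(\mathbf x,y)$ and $y_0=\psi_{\alpha,0}(\mathbf x,y)$. The local coordinate changes $(\mathbf x,y)\mapsto(\mathbf x,y_0)$ and $(\mathbf x,y)\mapsto(\mathbf s,y)$ have Jacobians $J_\alpha$ and $\Delta_\varepsilon$.

In the coordinates $(\mathbf x,y_0)$, the function $H_j$ depends only on $y_0,x_0,\dots,x_{j-1}$. So $(\mathbf x,y_0)\mapsto(\mathbf s,y_0)$ is triangular with Jacobian $1$. Hence $(\mathbf s,y)\mapsto(\mathbf s,y_0)$ has Jacobian $J_\alpha/\Delta_\varepsilon$. At $\mathbf s=\xi\mathbf 1$ this says $|\det D\phi_\alpha|=J_\alpha/\Delta_\varepsilon$, which gives the probability and the conditional law.

*Regularity.* Differentiate $\mathbf G(y)=\mathbf H(\xi\mathbf 1+\varepsilon\mathbf G(y),y)$ a total of $k\le r+1$ times. Apart from $\partial_y^k\mathbf H$, each term is a derivative of $\mathbf H$, of norm $O(\tau)$, applied to at least one factor $\varepsilon D^l\mathbf G$ with $1\le l\le k$. The factor with $l=k$ occurs linearly. By induction and (7),
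$$|D^k\mathbf G|\le K_k-1+C\varepsilon\tau .$$
In particular $|D^k\mathbf x^\varepsilon|\le C\varepsilon$. Then (7), (T3) and Lemma 5 give, for $k\le r$,
$$|D^k\log[P_\alpha\rho]_\varepsilon|\le K_k-1+C\varepsilon\kappa+C\varepsilon\tau .$$
Both bounds are at most $K_k$ when $\delta$ is small. ∎

Define
$$\omega_k=\sum_\alpha p_\alpha w_\alpha^k\min(1,\varepsilon w_\alpha).$$
Under (M$_k$), $\omega_k\to0$ as $\varepsilon\to0$. Also $\varepsilon\le\omega_1\le\omega_2$. In the setting of Theorem 2(3), $\omega_2\le C\varepsilon^{\beta-2}$. We will repeatedly use
$$\sum_{\rm good}\varepsilon\,p_\alpha w_\alpha^{k+1}+\sum_{\rm bad}p_\alpha w_\alpha^k\le C\omega_k,\qquad\text{and}\qquad 1\le C\varepsilon w_\alpha\ \text{ for bad }\alpha. \tag{9}$$

We have no description of the coupled dynamics on bad excursions. The next lemma makes one unnecessary.

**Lemma 7.** Let $k\in\{1,2\}$. Under (M$_k$), $\ 1-\sum_{\rm good}m_\alpha\le C\varepsilon^k\omega_k$.

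*Proof.* Put $I_{\alpha,l}=\int\mathcal D_l(P_\alpha\rho)\,dy$. By (8) and (9),
$$\sum_{\rm good}m_\alpha=\sum_{l\le k}\frac{\varepsilon^l}{l!}\sum_{{\rm all}\ \alpha}I_{\alpha,l}+O(\varepsilon^k\omega_k).$$
We have $\sum_\alpha I_{\alpha,0}=1$. It remains to show that $\sum_\alpha I_{\alpha,l}=0$ for $1\le l\le k$.

Take $l=2$. With vector indices contracted,
$$I_{\alpha,2}=\sum_{i,j\le\tau_\alpha}\partial_{x_i}\partial_{x_j}\int H_iH_j\,P_\alpha\rho\,dy .$$
Fix $i\le j$, and sum the $(i,j)$ term over all $\alpha$ with $\tau_\alpha\ge j$. Termwise differentiation is allowed because $\sum p_\alpha\kappa_\alpha^2<\infty$. By (5), the sum of the integrals does not depend on $x_j$. So the result is $0$.

Consequently, for each $N$, the terms with $i,j\le N$ sum to zero. For a given $\alpha$, these terms make up $I_{\alpha,2}$ with $\mathbf H$ replaced by $(H_j1_{j\le N})_j$. The proof of Lemma 5 applies unchanged to this truncation, and bounds their total by $Cp_\alpha w_\alpha^2$ uniformly in $N$. Let $N\to\infty$ and use dominated convergence. The case $l=1$ is the same, with one index. ∎

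## 4. The corrector

Write $\mathbb E_\ell$ for integration, under the law $\ell$, over the union of the good events of Lemma 6. On the $\alpha$-th event put $\tau=\tau_\alpha$ and $\ell'=(\xi',g',\rho')=\ell_\alpha$.

The functionals $U$, $Q$ and $V$ used below are linear combinations of finitely many fixed families built from the frozen dynamics. The coefficients are derivatives of a test function $f$. We take $r$ so large that these families, and the $x$-derivatives of them that we use, are bounded on $C^{r-3}(Y)$. Their definitions do not involve $r$.

**Lemma 8.** Assume (M$_1$). Let $v$ be bounded and Lipschitz, and let $V(x)$ be a bounded Lipschitz family of functionals on $C^{r-3}(Y)$. Then
$$\mathbb E_\ell\Big[\sum_{j<\tau}v(x_j,y_j)+V(\xi')[\rho']\Big]=\hat v(\xi)[\rho]+V(\xi)[P_\xi\rho]+O(\omega_1).$$

*Proof.* For good $\alpha$ we have $|\mathbf x^\varepsilon-\xi\mathbf 1|\le C\varepsilon\tau$. So replacing $\mathbf x^\varepsilon$ by $\xi\mathbf 1$ changes $S_\alpha v$ by $O(\varepsilon\tau^2)$, and replacing $\xi'$ by $\xi$ changes $V$ by $O(\varepsilon\tau)$. By (8), $[P_\alpha\rho]_\varepsilon=P_\alpha\rho|_{\xi\mathbf 1}+O(p\varepsilon w)$. Each good term thus differs from its frozen value by $O(\varepsilon pw^2)$. The frozen bad terms are $O(p\tau)$. Apply (9). ∎

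**Proposition 9.** Assume (M$_2$) and $\bar b\equiv0$. For $f$ with $\nabla f\in C_b^\infty$, there is a function $\Theta_f$ on standard pairs, linear in $f$, such that $\Theta_f=O(\varepsilon)$ and
$$\mathbb E_\ell\Big[f(x_\tau)-f(x_0)-\varepsilon^2\sum_{j<\tau}\mathcal Lf(x_j)+\Theta_f(\ell')\Big]=\Theta_f(\ell)+O(\varepsilon^2\omega_2).$$
The implied constants are at most $C\|\nabla f\|_{C^r}$.

*Proof.* Put $v=b\cdot\nabla f$ and $e=a\cdot\nabla f+\frac12\, b\otimes b:\nabla^2f-\mathcal Lf$. Taylor expansion of each step of (1) gives
$$f(x_\tau)-f(x_0)-\varepsilon^2\sum_{j<\tau}\mathcal Lf(x_j)=\varepsilon\sum_{j<\tau}v(x_j,y_j)+\varepsilon^2\sum_{j<\tau}e(x_j,y_j)+O(\varepsilon^3\tau). \tag{10}$$

*Step 1: expansion on one branch.* Let $U=\hat vR=\nabla f\cdot\chi$, which is of class $\mathcal C^2$. Define
$$\langle U,\ell\rangle=U(\xi)[\rho]+\varepsilon\sum_k\partial_kU(\xi)[g^k\rho].$$
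For $\Psi(\mathbf x,y)$, define a function of $\mathbf x$ by
$$F_\alpha\Psi=\int S_\alpha v\;\Psi\,dy+U(x_\tau)[\Psi(\mathbf x,\cdot)].$$
By (6), for all $x$ and all smooth $\varphi$,
$$\sum_\alpha(F_\alpha P_\alpha\varphi)(x\mathbf 1)=U(x)[\varphi]. \tag{11}$$

Let $\alpha$ be good and $\Phi=P_\alpha\rho$. Expand $U$ around $\xi$ and use $G_\tau[\Phi]_\varepsilon=[H_\tau\Phi]_\varepsilon$. By Lemma 6 and then (8),
$$\begin{aligned}m_\alpha\langle U,\ell_\alpha\rangle&=U(\xi)\big[[\Phi]_\varepsilon\big]+\varepsilon\sum_k\partial_kU(\xi)\big[[H^k_\tau\Phi]_\varepsilon\big]+O(p\varepsilon^2\tau^2)\\&=U(\xi)[\Phi+\varepsilon\mathcal D_1\Phi]+\varepsilon\sum_k\partial_kU(\xi)[H_\tau^k\Phi]+O(p\varepsilon^2w^2).\end{aligned}$$
Here and in Step 2, functions of $\mathbf x$ outside $[\,\cdot\,]_\varepsilon$ are evaluated at $\xi\mathbf 1$. Again by (8),
$$\int[S_\alpha v\,\Phi]_\varepsilon\,dy=\int\big(S_\alpha v\,\Phi+\varepsilon\mathcal D_1(S_\alpha v\,\Phi)\big)\,dy+O(p\tau\varepsilon^2w^2).$$
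By the product rule, the first-order terms of these two expansions add up to $\varepsilon\sum_j\partial_{x_j}\cdot F_\alpha(H_j\Phi)$.

Let $\nabla_i=\sum_{j=i}^\tau\partial_{x_j}$, and recall that $H_j=\sum_{i\le j}c_i$. The contribution of $\alpha$ to $\mathbb E_\ell\big[\sum_{j<\tau}v(x_j,y_j)+\langle U,\ell'\rangle\big]$ is therefore
$$F_\alpha\Phi+\varepsilon\sum_{i=0}^\tau\nabla_i\cdot F_\alpha(c_i\Phi)+O(p\varepsilon^2w^3). \tag{12}$$

*Step 2: summation over branches.* For every $\alpha$, we have $F_\alpha\Phi=O(p\tau)$ and $\nabla_i\cdot F_\alpha(c_i\Phi)=O(p\tau\kappa)$. By (9), we may sum the main terms of (12) over all $\alpha$, and replace $c_i$ by $b_{i-1}$ for $i\ge1$, with total error $O(\varepsilon\omega_2)$.

By (11), the terms $F_\alpha\Phi$ sum to $U(\xi)[\rho]$. Also $c_0\Phi=P_\alpha(g\rho)$, and $\nabla_0$ is differentiation along constant sequences. So, by the derivative of (11), the terms with $i=0$ sum to $\varepsilon\sum_k\partial_kU(\xi)[g^k\rho]$. Hence
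$$\mathbb E_\ell\Big[\sum_{j<\tau}v(x_j,y_j)+\langle U,\ell'\rangle\Big]=\langle U,\ell\rangle+\varepsilon Q(\xi)[\rho]+O(\varepsilon\omega_2), \tag{13}$$
where
$$Q(x)[\rho]=\sum_\alpha\sum_{i=1}^{\tau_\alpha}\nabla_i\cdot F_\alpha(b_{i-1}P_\alpha\rho)\Big|_{x\mathbf 1}.$$
The $(\alpha,i)$ term and its $x$-derivative are $O(p\tau\kappa^2)$. So $Q$ is $\mathcal C^1$ by (M$_2$).

*Step 3: the mean of $Q$.* At $x\mathbf 1$, the operator $\nabla_i$ is differentiation in $z$ along $\mathbf x^i(x,z)$. Along that sequence,
$$F_\alpha(b^k_{i-1}P_\alpha h_x)=\int b_{i-1}^k\sum_{j<i}v_j\;P_\alpha h_x\,dy+\sum_l\Gamma_{\alpha,i}^{kl}(x,z)\,\partial_lf(z).$$
For fixed $i$, the first term summed over $\{\alpha:\tau_\alpha\ge i\}$ does not depend on $z$, by (5). Lemma 4 then gives
$$Q(x)[h_x]=\bar\tau(x)\sum_{k,l}\partial_{z^k}\big(\Gamma^{kl}(x,z)\,\partial_lf(z)\big)\big|_{z=x}.$$
By (4), this says that $(Q+\hat e)(x)[h_x]=0$.

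*Step 4: the second corrector.* The family $V=(Q+\hat e)R$ is $\mathcal C^1$. By Lemma 8 and (6),
$$\mathbb E_\ell\Big[\sum_{j<\tau}e(x_j,y_j)+V(\xi')[\rho']\Big]=V(\xi)[\rho]-Q(\xi)[\rho]+O(\omega_1). \tag{14}$$
Set $\Theta_f(\ell)=\varepsilon\langle U,\ell\rangle+\varepsilon^2V(\xi)[\rho]$. Add $\varepsilon$ times (13) to $\varepsilon^2$ times (14), and use (10). ∎

## 5. Proof of Theorem 2

Changing the density of $y_0$ changes the law of the process, in total variation, by at most the $L^1$ distance between the densities. So we may assume that the density $\rho_0$ is smooth and positive. Choose the $K_k$ so that $\ell_0=(x_0,0,\rho_0)$ is a standard pair.

Iterating Lemma 6 produces symbols $\alpha_n$, return times $t_n$ with $t_0=0$, and standard pairs $\ell_n=(\xi_n,g_n,\rho_n)$. Let $\zeta$ be the first step at which the orbit lies outside all the good events. For $n\ge\zeta$, put $\alpha_n=\dagger$, $t_n=t_{\zeta-1}$ and $\ell_n=\ell_{\zeta-1}$.

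Let $\mathcal F_n=\sigma(\alpha_1,\dots,\alpha_n)$. On $\{n<\zeta\}$, the conditional law of $(x_{t_n},y_{t_n})$ given $\mathcal F_n$ is $\ell_n$. Moreover $\mathbb P(\alpha_{n+1}=\alpha\mid\mathcal F_n)\le Cp_\alpha$. Define the stopping time
$$N(k)=\min\{n:\ t_n\ge k\text{ or }n=\zeta\}\le k .$$

### Part 2

Fix a horizon $\mathsf T$ and put $n_\varepsilon=\lfloor\mathsf T\varepsilon^{-2}\rfloor$. By Lemma 7 and (M$_2$), for each $\eta>0$,
$$\mathbb P(\zeta\le n_\varepsilon)\le C\omega_2,\qquad\mathbb P\Big(\max_{n<n_\varepsilon}\varepsilon(t_{n+1}-t_n)>\eta\Big)\le C\varepsilon^{-2}\sum_{\tau_\alpha>\eta/\varepsilon}p_\alpha\to0. \tag{15}$$

*Tightness.* Apply Proposition 9 to the coordinate functions, and set
$$Z_n=\xi_n+\varepsilon\int g_n\rho_n\,dy+\Theta_{\rm id}(\ell_n).$$
Proposition 9 and Lemma 7 give $\mathbb E[Z_{n+1}-Z_n\mid\mathcal F_n]=O(\varepsilon^2)$. Also $|Z_{n+1}-Z_n|\le C\varepsilon(t_{n+1}-t_n)$, so the conditional second moments of the increments are $O(\varepsilon^2)$. For bounded stopping times $\sigma$ it follows that
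$$\mathbb E\max_{j\le n}|Z_{\sigma+j}-Z_\sigma|\le C(\varepsilon\sqrt n+\varepsilon^2n).$$
By Aldous's criterion and (15), $Z_{\lfloor t/\varepsilon^2\rfloor}$ is tight with continuous limits.

On $\{\zeta>n_\varepsilon\}$, the map $k\mapsto N(k)$ is $1$-Lipschitz for $k\le n_\varepsilon$. By (15), $\max_{k\le n_\varepsilon}|x_k-Z_{N(k)}|\to0$ in probability. Hence $X^\varepsilon$ is also tight with continuous limits.

*The martingale estimate.* Let $u(t,x)$ be smooth in $x$, with $u,\partial_tu,\partial_t^2u$ bounded in $C^{r+1}(\mathbb R^d)$. Put
$$\mathcal M_k=u(\varepsilon^2k,x_k)-\varepsilon^2\sum_{j<k}(\partial_t+\mathcal L)u(\varepsilon^2j,x_j),\qquad \mathcal M_n'=\mathcal M_{t_n}+\Theta_{u(\varepsilon^2t_n,\cdot)}(\ell_n).$$
Freezing the time argument of $u$ during an excursion of length $\tau$ changes $\mathcal M'_{n+1}-\mathcal M'_n$ by $O(\varepsilon^3\tau^2)$. So Proposition 9 and Lemma 7 give
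$$\mathbb E[\mathcal M'_{n+1}-\mathcal M'_n\mid\mathcal F_n]=O(\varepsilon^2\omega_2).$$
Let $k\le k'\le n_\varepsilon$, and let $\Xi$ be $\mathcal F_{N(k)}$-measurable with $|\Xi|\le1$. Multiply by the $\mathcal F_n$-measurable variable $\Xi\,1_{\{N(k)\le n<N(k')\}}$ and sum over $n$. Since $\Theta=O(\varepsilon)$, we obtain
$$\big|\mathbb E\big[\Xi\,(\mathcal M_{t_{N(k')}}-\mathcal M_{t_{N(k)}})\big]\big|\le C\omega_2. \tag{16}$$

Take $u=f\in C_c^\infty$, and let $\Xi$ be a continuous function of finitely many $Z_{N(k_i)}$ with $k_i\le k$. By (15), $\mathcal M_{t_{N(k)}}-\mathcal M_k\to0$ boundedly in probability. So (16) shows that every limit point of $X^\varepsilon$ solves the martingale problem for $\mathcal L$. That problem is well posed, which proves part 2.

### Part 3

We use Oleinik's regularity theorem [SV, §3.2]. It states that if $\tilde a,\Sigma\in C_b^\infty$ and $\Sigma\ge0$, then the diffusion semigroup preserves $C_b^\infty$ and is bounded in each $C^n$ norm on bounded time intervals.

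By approximation, assume $f\in C_b^\infty$. Let $k=\lfloor t/\varepsilon^2\rfloor$ and $u(s,x)=\mathbb E_xf(X_{\varepsilon^2k-s})$ for $s\le\varepsilon^2k$. Extend $u$ for one further unit of time by its quadratic Taylor polynomial in $s$. Then $u$ has the bounds required for (16), with constant $C\|f\|_{C^{r+6}}$. Moreover
$$\mathcal M_k=f(X_t^\varepsilon),\qquad \mathcal M_0=\mathbb Ef(X_t)+O(\varepsilon^2).$$
By (16), $\mathbb E\mathcal M_{t_{N(k)}}=\mathcal M_0+O(\omega_2)$.

The event $\{N(k)=\zeta\}$ has probability $O(\omega_2)$. Outside it, $|\mathcal M_{t_{N(k)}}-\mathcal M_k|\le C\varepsilon(t_{N(k)}-k)$, and
$$\mathbb E\big[(t_{N(k)}-k)1_{\{N(k)<\zeta\}}\big]\le C\sum_\alpha p_\alpha\tau_\alpha\,\mathbb E\,\#\{n<\zeta:\ k-\tau_\alpha\le t_n<k\}\le C\sum_\alpha p_\alpha\tau_\alpha^2 .$$
The total error is therefore $O(\omega_2)=O(\varepsilon^{\beta-2})$.

### Part 1

By Lemma 3, $\bar b\in C_b^1$. For $f\in C_c^\infty$, put $v=(b-\bar b)\cdot\nabla f$, $V=\hat vR$ and $\Theta_f(\ell)=\varepsilon V(\xi)[\rho]$. Lemma 8 and (6) give
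$$\mathbb E_\ell\Big[f(x_\tau)-f(x_0)-\varepsilon\sum_{j<\tau}(\bar b\cdot\nabla f)(x_j)+\Theta_f(\ell')\Big]=\Theta_f(\ell)+O(\varepsilon\omega_1).$$
Tightness on the time scale $\varepsilon^{-1}$ is immediate, since each step is $O(\varepsilon)$. By Lemma 7 with $k=1$, the arguments for (15) and (16) apply with $\varepsilon$, $\omega_1$ and $\bar b\cdot\nabla$ in place of $\varepsilon^2$, $\omega_2$ and $\mathcal L$. So every limit point solves the martingale problem for $\bar b\cdot\nabla$. Its only solution is the solution of $\dot X=\bar b(X)$. ∎

## 6. Proof of Theorem 1

Theorem 1 follows from Theorem 2 and the next proposition.

**Proposition 10.** Let $(T_x)$ be an intermittent family and let $\beta<1/\gamma_+$. Then there is a smooth sequential tower over $Y=[0,1]$ with $\sum p_\alpha\tau_\alpha^\beta\kappa_\alpha^k<\infty$ for all $k$.

*Proof.* Let $\alpha=(n,i)$ stand for $n-1$ steps in the first branch followed by one step in branch $i\ge1$. Put $\tau_\alpha=n$, and let $\psi_{\alpha,j}$ be the corresponding compositions of inverse branches. On the first branch $T_xy\ge y+cy^2$, so every $y>0$ eventually leaves it. This gives (T1).

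*Logarithmic coordinates.* For $1\le m\le n$, write $\psi_{\alpha,n-m}=z_m=e^{-s_m}$. The point $z_1=E_i(x_{n-1},y)$ is bounded away from $0$. So $s_1$ and $\log|\partial_ys_1|$ are bounded, with bounded derivatives. For $m\ge2$,
$$s_m-q(x_{n-m},s_m)=s_{m-1},\qquad q(x,s)=\log\big(1+e^{-\gamma(x)s}\theta(x,e^{-s})\big). \tag{17}$$
For $s\ge0$, direct differentiation gives
$$q\asymp e^{-\gamma(x)s},\qquad|\partial_x^k\partial_s^lq|\le C(1+s)^kq,\qquad\partial_sq=-\gamma(x)q+O(qe^{-\gamma_-s}). \tag{18}$$
Let $q_m$ and $d_m$ be the values of $q$ and $1-\partial_sq$ at $(x_{n-m},s_m)$. Then $d_m=e^{-q_m}T'_{x_{n-m}}(z_m)\ge c>0$. Put $\pi_m=\prod_{l=2}^md_l^{-1}$.

Let $\underline\gamma$ and $\overline\gamma$ be the minimum and maximum of $\gamma$ along $\mathbf x$. Since $q_m=s_m-s_{m-1}$,
$$\sum_mq_me^{-\gamma_-s_m}\le\int_0^\infty e^{-\gamma_-s}\,ds<\infty .$$
So (18) gives $\log\pi_m=-\sum_{l=2}^m\gamma(x_{n-l})q_l+O(1)$. Therefore
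$$\pi_m\le C\pi_l\quad(l\le m),\qquad\pi_m\le Cz_m^{\underline\gamma},\qquad\sum_mq_m\pi_m\le C. \tag{19}$$
By the first relation in (18), the increments of $e^{\gamma_-s_m}$ are bounded above, and those of $e^{\overline\gamma s_m}$ are bounded below by a positive constant. Hence
$$s_m\le C\log(m+1),\qquad z_m\le Cm^{-1/\overline\gamma}. \tag{20}$$

*Derivatives.* Differentiating (17) $k$ times in $(\mathbf x,y)$ gives $d_mD^ks_m=D^ks_{m-1}+\mathcal R_{m,k}$. Here $\mathcal R_{m,k}$ is a sum of boundedly many terms. Each is a derivative of $q$ applied to derivatives of $s_m$ of orders less than $k$ and to the projection $\mathbf x\mapsto x_{n-m}$, which has norm one. Thus
$$D^ks_m=\pi_mD^ks_1+\sum_{l=2}^m\frac{\pi_m}{\pi_{l-1}}\,\mathcal R_{l,k}.$$
Since $\sum_{l\le m}q_l\le s_m$, induction on $k$ using (18)–(20) gives
$$|D^ks_m|\le C_k\log^{C_k}(m+2). \tag{21}$$
If all $k$ derivatives are in $y$, then each term of $\mathcal R_{l,k}$ contains at least two derivatives of $s_l$ and no $x$-derivative of $q$. Inductively $|\mathcal R_{l,k}|\le Cq_l\pi_l^2$, and (19) gives
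$$|\partial_y^ks_m|\le C_k\pi_m. \tag{22}$$

*Verification of (T2).* By (20) and (21), $|D^kz_m|\le Cm^{-1/\gamma_+}\log^C(m+2)$, which is summable in $m$. Also $|\partial_yz_n|\le\sup|\partial_yE_i|<1$, since $T_x'\ge1$ on the first branch.

*Verification of (T3).* We have $J_\alpha=z_n\pi_n|\partial_ys_1|$, so
$$\log J_\alpha=\log|\partial_ys_1|-s_n-\sum_{m=2}^n\log d_m .$$
By (18), (19) and (22), $|\partial_y^l\log J_\alpha|\le C(1+\sum q_m\pi_m)\le C$ for $l\ge1$. By (18), (20) and (21), each mixed derivative is bounded by a constant times a power of $\log(n+2)$. So (T3) holds with $\kappa_\alpha=\exp\sqrt{\log n}$, which is $n^{o(1)}$.

*Moments.* By (19) and (20), $J_\alpha\le Cn^{-(1+\underline\gamma)/\overline\gamma}$. For admissible $\mathbf x$ we have $\overline\gamma-\underline\gamma\le C\delta_0$. Hence $p_\alpha\le Cn^{-1-1/\gamma_++C\delta_0}$. Choose $\delta_0$ so that $\beta+C\delta_0<1/\gamma_+$. ∎

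## 7. Sharpness

**Proposition 11.** The exponents $1$ and $1/\gamma_+-2$ in Theorem 1(3) cannot be increased, even for a fixed LSV map.

*Proof.* Fix $\gamma<1/2$. Take $d=1$, $a=0$, $x_0=0$ and $y_0$ uniform, and let $n=\lfloor\varepsilon^{-2}\rfloor$.

First let $b=u\circ T-u$, where $u\in C_c^\infty(0,1)$ and $\int u\,d\mu\ne\int u\,dy$. Then $b$ is smooth and $X\equiv0$. By mixing,
$$\mathbb E\sin x_n=\varepsilon\Big(\int u\,d\mu-\int u\,dy+o(1)\Big).$$
So the exponent cannot exceed $1$.

Next let $b=b(y)$ be centred with $b(0)>0$. Put $L=\log(1/\varepsilon)$ and $N=4L/(\varepsilon b(0))$. We use the following standard facts.

- $\operatorname{Leb}(\tau>N)\sim cN^{-1/\gamma}$, and an excursion of length $\tau$ moves $x$ by $\varepsilon(\tau b(0)+O(1))$.
- Given the first $j$ excursions, $y_{t_j}$ has density in $[C^{-1},C]$, and $x_{t_j}$ is determined up to $O(\varepsilon)$.
- $\|\max_{k\le n}|x_k|\|_{L^2}\le C$, by [KKM3, Theorem 2.4].

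Let $c'>0$ be small. For $j\le c'n$, let $A_j$ be the event that:

1. the first $j$ excursions are shorter than $N$, have total length at most $n/2$, and force $|x_{t_j}|\le L$;
2. the next excursion has length in $[N,2N]$;
3. the remaining displacement up to time $n$ is at most $L$ in absolute value.

For small $\varepsilon$, Markov's inequality and the facts above show that these conditions have successive conditional probabilities at least $\frac12$, $cN^{-1/\gamma}$ and $\frac12$. The events $A_j$ are disjoint, and each implies $x_n\ge L+1$. Hence
$$\mathbb P(x_n\ge L+1)\ge c\,\varepsilon^{1/\gamma-2}L^{-1/\gamma}.$$
On the other hand $X_1$ is Gaussian, so $\mathbb P(X_1\ge L)\le e^{-cL^2}$. Take $f$ to be the translate by $L$ of a fixed smooth step function that rises from $0$ to $1$ on $[0,1]$. ∎

In the final example, all the frozen maps are rotated copies of one exponentially mixing map, and $\mu_x$ is constant. The mechanism is the $\varepsilon\log(1/\varepsilon)$ response of piecewise expanding maps [Ke, Ba], created here by the coupling itself.

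**Proposition 12.** There is a system (1) on $\mathbb R^2\times(\mathbb R/\mathbb Z)$ with $a=0$, $b\in C_b^\infty$ and $\bar b\equiv0$ that has the following properties. Each $T_x$ preserves Lebesgue measure and is conjugate by a rotation, depending smoothly on $x$, to the full tent map. For uniform $y_0$, the second coordinate of $X_1^\varepsilon/\log_2(1/\varepsilon)$ converges to $-1$ in probability. In particular, $X^\varepsilon$ is not tight.

*Proof.* Let $T(u)=2\min(u,1-u)$ and $v(u)=\cos2\pi u$. Let $\varphi$ be smooth and $1$-periodic with mean zero, with $\varphi=0$ on $[-\frac14,\frac14]$ and $\varphi(\frac12)=1$. For $x=(x^1,x^2)$, set
$$T_xy=x^1+T(y-x^1),\qquad b(x,y)=\big(\varphi(y-x^1),\,v(y-x^1)\big).$$
Then $u_k=y_k-x_k^1$ evolves autonomously under $S=T-\varepsilon\varphi$. For small $\varepsilon$, this map has two monotone branches onto $[0,1-\varepsilon]$. Let $P$ be its transfer operator.

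The map $S^2$ has four branches, of length $\frac14+O(\varepsilon)$ and absolute slope $4+O(\varepsilon)$. So the Lasota–Yorke inequality holds uniformly in $\varepsilon$. By spectral stability [Ke, KL], there is an invariant density $h$ such that
$$\Big\|P^j\rho-h\int\rho\Big\|_{BV}\le C\vartheta^j\|\rho\|_{BV},$$
with $C$ and $\vartheta<1$ independent of small $\varepsilon$.

Put $m=\int vh=\sum_{j\ge0}\int v\,P^j(P1-1)$. We have $P1-1=-1_I+\varepsilon\varrho$, where $I=[1-\varepsilon,1]$, $\|\varrho\|_{BV}\le C$ and $\int\varrho=1$.

Choose $N$ with $\frac18<2^N\varepsilon\le\frac14$. For $1\le j\le N$ we have $P^j1_I=2^{-j}1_{[0,2^j\varepsilon]}$. So for $j<N$, the $j$-th term of the series for $m$ is
$$-\varepsilon\big(1+O(2^j\varepsilon)\big)+\varepsilon\big(m+O(\vartheta^j)\big).$$
The function $P^N(P1-1)$ has mean zero and $BV$ norm $O(\varepsilon)$, so the remaining terms sum to $O(\varepsilon)$. Thus $m=-\varepsilon N(1-m)+O(\varepsilon)$, which gives $m=-\varepsilon N+O(\varepsilon)$.

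For $n=\lfloor\varepsilon^{-2}\rfloor$, the second coordinate of $x_n$ is $x_0^2+\varepsilon\sum_{k<n}v(u_k)$. By the uniform spectral gap, it has mean $-N+O(1)$ and variance $O(1)$. Since $N=\log_2(1/\varepsilon)+O(1)$, the result follows. ∎

## References

[An] D. V. Anosov, Averaging in systems of ordinary differential equations with rapidly oscillating solutions, *Izv. Akad. Nauk SSSR Ser. Mat.* 24 (1960).

[AM] M. Antoniou, I. Melbourne, Rate of convergence in the weak invariance principle for deterministic systems, *Comm. Math. Phys.* 369 (2019).

[Ba] V. Baladi, On the susceptibility function of piecewise expanding interval maps, *Comm. Math. Phys.* 275 (2007).

[BT] V. Baladi, M. Todd, Linear response for intermittent maps, *Comm. Math. Phys.* 347 (2016).

[CD] N. Chernov, D. Dolgopyat, Brownian Brownian motion I, *Mem. Amer. Math. Soc.* 198 (2009).

[CFKMZ] I. Chevyrev, P. K. Friz, A. Korepanov, I. Melbourne, H. Zhang, Deterministic homogenization under optimal moment assumptions for fast-slow systems. Part 2, *Ann. Inst. H. Poincaré Probab. Statist.* 58 (2022).

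[DL1] J. De Simoi, C. Liverani, The martingale approach after Varadhan and Dolgopyat, arXiv:1402.0090.

[DL2] J. De Simoi, C. Liverani, Limit theorems for fast-slow partially hyperbolic systems, *Invent. Math.* 213 (2018).

[Do] D. Dolgopyat, Averaging and invariant measures, *Mosc. Math. J.* 5 (2005).

[DoL] D. Dolgopyat, C. Liverani, Energy transfer in a fast-slow Hamiltonian system, *Comm. Math. Phys.* 308 (2011).

[EGK] M. Engel, M.-A. Gkogkas, C. Kuehn, Homogenization of coupled fast-slow systems via intermediate stochastic regularization, *J. Stat. Phys.* 183 (2021).

[FK] P. K. Friz, Y. Kifer, Almost sure diffusion approximation in averaging via rough paths theory, *Electron. J. Probab.* 29 (2024).

[FV] N. Fleming-Vázquez, Functional correlation bounds and optimal iterated moment bounds for slowly-mixing nonuniformly hyperbolic maps, arXiv:2106.06486.

[Gd] I. J. Good, Generalizations to several variables of Lagrange's expansion, with applications to stochastic processes, *Proc. Cambridge Philos. Soc.* 56 (1960).

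[Go] S. Gouëzel, Central limit theorem and stable laws for intermittent maps, *Probab. Theory Related Fields* 128 (2004).

[Ke] G. Keller, Stochastic stability in some chaotic dynamical systems, *Monatsh. Math.* 94 (1982).

[KL] G. Keller, C. Liverani, Stability of the spectrum for transfer operators, *Ann. Scuola Norm. Sup. Pisa* 28 (1999).

[KM] D. Kelly, I. Melbourne, Deterministic homogenization for fast-slow systems with chaotic noise, *J. Funct. Anal.* 272 (2017).

[Ki] Y. Kifer, Large deviations and adiabatic transitions for dynamical systems and Markov processes in fully coupled averaging, *Mem. Amer. Math. Soc.* 201 (2009).

[Ko] A. Korepanov, Linear response for intermittent maps with summable and nonsummable decay of correlations, *Nonlinearity* 29 (2016).

[KKM1] A. Korepanov, Z. Kosloff, I. Melbourne, Averaging and rates of averaging for uniform families of deterministic fast-slow skew product systems, *Studia Math.* 238 (2017).

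[KKM2] A. Korepanov, Z. Kosloff, I. Melbourne, Explicit coupling argument for non-uniformly hyperbolic transformations, *Proc. Roy. Soc. Edinburgh Sect. A* 149 (2019).

[KKM3] A. Korepanov, Z. Kosloff, I. Melbourne, Deterministic homogenization under optimal moment assumptions for fast-slow systems. Part 1, *Ann. Inst. H. Poincaré Probab. Statist.* 58 (2022); arXiv:2006.11422.

[KLe] A. Korepanov, J. Leppänen, Loss of memory and moment bounds for nonstationary intermittent dynamical systems, *Comm. Math. Phys.* 385 (2021).

[LSV] C. Liverani, B. Saussol, S. Vaienti, A probabilistic approach to intermittency, *Ergodic Theory Dynam. Systems* 19 (1999).

[LW] Z. Liu, Z. Wang, Wasserstein convergence rates in the invariance principle for deterministic dynamical systems, arXiv:2204.00263.

[MS] I. Melbourne, A. M. Stuart, A note on diffusion limits of chaotic skew-product flows, *Nonlinearity* 24 (2011).

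[PSV] G. Papanicolaou, D. Stroock, S. R. S. Varadhan, Martingale approach to some limit theorems, *Duke Univ. Math. Ser.* III (1977).

[SV] D. Stroock, S. R. S. Varadhan, *Multidimensional Diffusion Processes*, Springer, 1979.
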